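\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Ent}{\mathbf{Ent}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\lbar}{\overline{\lambda}}
\newcommand{\PJS}{P_{\mathrm{JS}}}
\newcommand{\Pzz}{P_{\mathrm{zz}}}
\newcommand{\Tmix}{T_{\mathrm{mix}}}

\title{Optimal Mixing of the Jerrum-Sinclair Chain by Vertex Deletion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof that, for every fixed edge weight $\lambda>0$, the
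Jerrum-Sinclair chain on the matchings of a graph with $n$ vertices and $m$
edges mixes in $O(m\log n)$ steps. This implies the $\widetilde O(\Delta^2m)$
bound of Chen, Feng, Ju, Miao, Yin and Zhang (2025) for maximum degree $\Delta$,
and removes a logarithm from the bound of Miao and Yin (2026) for this chain.

The proof is one induction on the number of vertices. It yields the Poincar\'e,
modified log-Sobolev and log-Sobolev inequalities together, and it uses no
canonical paths, couplings or spectral independence.
\end{abstract}

\section{Introduction}\label{sec:intro}

Sampling a random matching was among the first problems solved by proving that
a Markov chain mixes rapidly. The chain of Jerrum and Sinclair~\cite{JS89} has
served ever since as a test case for methods of bounding mixing times.

Throughout, $G=(V,E)$ is a simple graph with $n$ vertices, $m\ge1$ edges and
maximum degree~$\Delta$. We fix $\lambda>0$ and put $\lbar=\max\{1,\lambda\}$.
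The \emph{monomer-dimer distribution} on the set $\cM_G$ of matchings is
\[
 \mu(M)=\lambda^{|M|}/Z_G,\qquad Z_G=\sum_{M\in\cM_G}\lambda^{|M|}.
\]
A vertex is \emph{free} in $M$ if no edge of $M$ contains it. From the state
$M$, the Jerrum-Sinclair chain $\PJS$ draws a uniform edge $e\in E$ and forms a
proposal $M'$:
\begin{enumerate}
\item if $e\in M$, then $M'=M\setminus\{e\}$;
\item if both ends of $e$ are free, then $M'=M\cup\{e\}$;
\item if exactly one end of $e$ is free, then $e$ replaces the edge of $M$ at
      the other end;
\item in the remaining case, $M'=M$.
\end{enumerate}
It moves to $M'$ with probability $\min\{1,\mu(M')/\mu(M)\}$ and otherwise stays
at $M$. The lazy chain is $\Pzz=\frac12(I+\PJS)$. Its mixing time $\Tmix(\Pzz)$
is the least $t$ such that, from every start, the law after $t$ steps is within
total variation distance $1/(2\mathrm e)$ of $\mu$.

Canonical paths give $\Tmix(\Pzz)=O_\lambda(mn^2\log n)$~\cite{JS89,Sin92}.
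Chen, Feng, Ju, Miao, Yin and Zhang improved this by combining transport flows
with a local-to-global theorem.

\begin{theorem}[{\cite[Theorem 2]{CFJMYZ25}}]\label{thm:old}
$\Tmix(\Pzz)=O_\lambda\bigl(\Delta m\cdot\min\{n,\ \Delta\log\Delta\cdot\log n\}\bigr)$.
\end{theorem}

Here logarithms are understood to be at least $1$. More recently, Miao and
Yin~\cite{MY26} obtained $O_\lambda(m\log^2n)$ for Glauber dynamics and, by
comparison, for the Jerrum-Sinclair chain. They start from the degree-free
spectral independence theorem of Chen, Chen and Zhang~\cite{CCZ26}, and reach a
log-Sobolev inequality through field dynamics and low-degree approximation.

We prove the following stronger form of Theorem~\ref{thm:old} by a direct
argument.

\begin{theorem}\label{thm:mix}
For every simple graph and every $\lambda>0$,
\[
 \Tmix(\Pzz)=O\bigl(\lbar\,m\,(\log n+\log\log(\mathrm e\lbar))\bigr)
 =O_\lambda(m\log n),
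\]
where the first implied constant is absolute.
\end{theorem}

The order $m\log n$ cannot be improved in general, as coupon collecting on a
union of disjoint edges shows. The proof has two ideas, outlined in
Section~\ref{sec:outline}:
\begin{itemize}
\item We strengthen the functional inequality by a term that measures how the
      mean of the function changes when one vertex is deleted.
\item We condition on the partner of that vertex. One move of the chain connects
      the resulting conditional distributions, up to an error which is exactly
      the added term for a smaller graph.
\end{itemize}

\section{Technical Results and Proof Outline}\label{sec:outline}

For a distribution $\pi$, write $\Var_\pi[f]=\E_\pi f^2-(\E_\pi f)^2$ and
$\Ent_\pi[f]=\E_\pi[f\log f]-\E_\pi f\log\E_\pi f$. Call two matchings
\emph{adjacent} if one arises from the other by adding an edge, or by replacing
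an edge with a different edge that shares an endpoint with it. These are the
pairs of distinct states between which $\PJS$ can move, and for them
$\mu(M)\PJS(M,M')=\frac1m\min\{\mu(M),\mu(M')\}$. So the Dirichlet form of
$\PJS$ is
\begin{equation}\label{eq:dirichlet}
 \cE(f,g)=\frac1m\sum_{\{M,M'\}}\min\{\mu(M),\mu(M')\}\,
 \bigl(f(M)-f(M')\bigr)\bigl(g(M)-g(M')\bigr),
\end{equation}
with the sum over unordered adjacent pairs. The Poincar\'e constant $\gamma$ and
the log-Sobolev constant $\rho$ are the largest numbers such that
$\gamma\Var_\mu[f]\le\cE(f,f)$ and $\rho\Ent_\mu[f^2]\le\cE(f,f)$ for all real $f$.

\subsection{Functional inequalities for the Jerrum-Sinclair chain}

\begin{theorem}\label{thm:main}
Let $L=3+\log\frac{(1+\lambda\Delta)^2}{\lambda}$. Then
\[
 \gamma\ge\frac1{\lbar m},\qquad \rho\ge\frac1{\lbar mL},\qquad\text{and}\qquad
 \Ent_\mu[f]\le\lbar m\,\cE(f,\log f)\quad\text{for all }f>0.
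\]
\end{theorem}

The last inequality is the modified log-Sobolev inequality. It gives
Theorem~\ref{thm:mix} by a standard argument, included in
Section~\ref{sec:mixing}.

\begin{remark}[comparison with the quantitative form of Theorem~\ref{thm:old}]
The bounds in \cite[Theorem~12]{CFJMYZ25} are
\begin{gather*}
 \gamma^{-1}=O\bigl(\lbar^3\log^2(1+\lbar)\,\Delta m\bigr),\qquad
 \rho^{-1}=O\bigl(\lbar^4\Delta^2\log(\lbar\Delta)\,m\bigr),\\
 \Tmix(\Pzz)=O\bigl(\lbar^3\Delta m\cdot
 \min\{n\log^2(1+\lbar),\ \lbar\Delta\log(\lbar\Delta)\log n\}\bigr).
\end{gather*}
Theorems~\ref{thm:mix} and~\ref{thm:main} imply the first and the third for all
$\lambda>0$. They imply the second for $\lambda=\Omega(1/\Delta)$, since then
$L=O(\log(2\lbar\Delta))$. This is the range in which it is proved
in~\cite[Section~4.5]{CFJMYZ25}. It cannot hold uniformly as $\lambda\to0$: on a
single edge with $\lambda\le1$, the indicator of that edge gives
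$\rho^{-1}\ge\log(1+1/\lambda)$.
\end{remark}

\subsection{A strengthened inequality}

We treat the three inequalities together, by fixing one row of the following
table.
\[
\begin{array}{l|c|c|c|c}
 & J & \Phi(x) & B(x,y) & \Theta(x,y)\\ \hline
 \text{Poincar\'e} & \mathbb R & x^2 & (x-y)^2 & (x-y)^2\\[2pt]
 \text{modified log-Sobolev} & (0,\infty) & x\log x & x\log\frac xy-x+y
   & (x-y)\log\frac xy\\[2pt]
 \text{log-Sobolev} & (0,\infty) & x\log x & x\log\frac xy-x+y
   & L(\sqrt x-\sqrt y)^2
\end{array}
\]
In each row, $B(x,y)=\Phi(x)-\Phi(y)-\Phi'(y)(x-y)$. Both $B$ and $\Theta$ are
nonnegative, jointly convex on $J^2$ and zero on the diagonal, and $\Theta$ is
symmetric. For a random variable $X$ with finitely many values in $J$, let
$\Ent^\Phi[X]=\E\Phi(X)-\Phi(\E X)$. This is the variance in the first row and
the entropy in the other two. Finally, put
\[
 \kappa=\lambda\Delta,\qquad
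 \Psi(a,y)=\min_{z\in J}\{B(a,z)+\kappa B(y,z)\}\ \ge0 .
\]

For an induced subgraph $H$ of $G$, let $\mu_H$ be its monomer-dimer
distribution, and let $\E_H$ and $\Ent^\Phi_H$ refer to $\mu_H$. Since
$\cM_{H-v}\subseteq\cM_H$, a function on $\cM_H$ is also a function on
$\cM_{H-v}$.

\begin{definition}[energy and slack]
For $f:\cM_H\to J$, let
\[
 \cD_H(f)=\sum_{\{M,M'\}}\min\{\mu_H(M),\mu_H(M')\}\,\Theta\bigl(f(M),f(M')\bigr),
 \qquad S_H(f)=\lbar\,\cD_H(f)-\Ent^\Phi_H[f],
\]
with the sum over unordered adjacent pairs in $\cM_H$.
\end{definition}

\begin{theorem}[vertex-deletion inequality]\label{thm:deletion}
For every induced subgraph $H$ of $G$ and every $f:\cM_H\to J$, we have
$S_H(f)\ge0$. Moreover, for every vertex $v$ of $H$,
\begin{equation}\label{eq:deletion}
 S_H(f)\ge\Psi\bigl(\E_Hf,\ \E_{H-v}f\bigr).
\end{equation}
\end{theorem}

Theorem~\ref{thm:main} is the statement $S_G(f)\ge0$. Indeed,
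by~\eqref{eq:dirichlet}, in the three rows $\cD_G(f)$ equals $m\,\cE(f,f)$,
$m\,\cE(f,\log f)$ and $Lm\,\cE(\sqrt f,\sqrt f)$ respectively. For the
log-Sobolev inequality with an arbitrary real $g$, take $f=g^2+\delta$, let
$\delta\downarrow0$, and use $\cE(|g|,|g|)\le\cE(g,g)$.

\paragraph{Why the induction closes.}
Consider the variance, where $\Psi(a,y)=\frac{\kappa}{1+\kappa}(a-y)^2$.
Conditioning on the partner of $v$ leaves monomer-dimer models on smaller graphs.
It remains to compare the mean $a_u$ of $f$ given $uv\in M$ with the mean $c$
given that $v$ is free.

Take a sample in which $v$ is free and apply the proposal for the edge $uv$. The
new mean $b_u$ is one move away from $c$. It differs from $a_u$ because the
former partner $w$ of $u$, if there was one, is now free. This bias is the effect
of deleting $w$ from $H-v-u$, so~\eqref{eq:deletion} for $H-v-u$ controls it.
With some probability $s_u$ the vertex $u$ had no partner, and there is no bias.
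This leaves room for the inequality
\[
 (a_u-c)^2\le(\text{slack in }H-v-u)+(b_u-c)^2/s_u .
\]
The factor $1/s_u$ can be of order $\lambda\Delta$. However, the term is weighted
by the probability of the edge $uv$, which is at most $\lambda s_u$. The degree
therefore cancels.

\section{Two Elementary Inequalities}\label{sec:elementary}

Expanding the definition of $B$ gives, for every $z\in J$,
\begin{equation}\label{eq:bias}
 \E B(X,z)=\Ent^\Phi[X]+B(\E X,z).
\end{equation}
Hence $\Ent^\Phi[X]=\min_z\E B(X,z)$, with the minimum at $z=\E X$. In particular,
the minimum defining $\Psi(a,y)$ is attained at $z=(a+\kappa y)/(1+\kappa)$. This
point is affine in $y$ and $B$ is jointly convex, so $\Psi(a,y)$ is convex in $y$.

\begin{lemma}[mixture inequality]\label{lem:mixture}
Let $a,y,z\in J$ and $\frac1{1+\kappa}\le s\le1$, and put $b=sa+(1-s)y$. Then
\[
 B(a,z)\le\Psi(a,y)+B(b,z)/s .
\]
\end{lemma}

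\begin{proof}
Let $X$ equal $a$ with probability $s$, and $y$ otherwise. By~\eqref{eq:bias},
\[
 sB(a,z)\le\E B(X,z)=\Ent^\Phi[X]+B(b,z).
\]
Since $1-s\le\kappa s$, we also have
$\Ent^\Phi[X]=\min_{z'}\{sB(a,z')+(1-s)B(y,z')\}\le s\Psi(a,y)$.
\end{proof}

The next lemma is the only step that distinguishes the rows of the table. It is
immediate for the first two. For the third we use the log-Sobolev inequality of
Diaconis and Saloff-Coste~\cite[Theorem~A.1]{DS96}: if $\pi$ is a distribution on
at least two points, with smallest mass $\pi_*>0$, then every real $g$ satisfies
\begin{equation}\label{eq:ds}
 \Ent_\pi[g^2]\le\frac{\log(1/\pi_*-1)}{1-2\pi_*}\,\Var_\pi[g]
 \le\Bigl(2+\log\frac1{\pi_*}\Bigr)\Var_\pi[g].
\end{equation}
The fraction is read as $2$ when $\pi_*=1/2$. The second inequality holds because,
with $t=1/\pi_*-1$, the fraction equals $\log t+\frac{2\log t}{t-1}\le\log t+2$.

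\begin{lemma}[star inequality]\label{lem:star}
Let $\frac1{1+\kappa}\le r\le1$ and $0\le d\le\Delta$, and let
$c,b_1,\dots,b_d\in J$. Then some $z\in J$ satisfies
\[
 (\kappa+r)B(c,z)+\lambda r\sum_{i=1}^dB(b_i,z)\le\lambda r\sum_{i=1}^d\Theta(b_i,c).
\]
\end{lemma}

\begin{proof}
If $d=0$, take $z=c$. The same choice works in the first two rows, where
$\Theta(x,y)$ equals $B(x,y)$ and $B(x,y)+B(y,x)$ respectively.

In the third row, let $W=\kappa+r+\lambda rd\le1+2\kappa$. On $\{0,\dots,d\}$, set
$\pi(0)=(\kappa+r)/W$ and $g(0)=\sqrt c$, and for $i\ge1$ set
$\pi(i)=\lambda r/W$ and $g(i)=\sqrt{b_i}$. Then
$\pi_*=\lambda r/W\ge\lambda/(2(1+\kappa)^2)$, so $2+\log(1/\pi_*)\le L$. For
$z=\E_\pi g^2$, the left side of the claim equals $W\Ent_\pi[g^2]$.
By~\eqref{eq:ds}, this is at most
$WL\Var_\pi[g]\le WL\,\E_\pi[(g-g(0))^2]$, which is the right side.
\end{proof}

\section{Application to the Jerrum-Sinclair Chain}

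\subsection{The vertex-deletion inequality}

We use the usual recursion for matchings. Let $v$ be a vertex of an induced
subgraph $H$, and let $M\sim\mu_H$.
\begin{itemize}
\item The vertex $v$ is free with probability $Z_{H-v}/Z_H$. Given this,
      $M\sim\mu_{H-v}$.
\item For each neighbor $u$ of $v$, the edge $uv$ is in $M$ with probability
      $\lambda Z_{H-v-u}/Z_H$. Given this, $M\setminus\{uv\}\sim\mu_{H-v-u}$.
\end{itemize}
These probabilities sum to $1$ and $Z_{H-v-u}\le Z_{H-v}$. Hence every vertex is
free with probability at least $1/(1+\kappa)$.

\begin{proof}[Proof of Theorem~\ref{thm:deletion}]
We use induction on the number of vertices of $H$. If there are none, then
$S_H(f)=0$. Otherwise it suffices to prove~\eqref{eq:deletion} for each vertex
$v$, because $\Psi\ge0$.

Fix $v$. Below, $u$ ranges over the neighbors of $v$ in $H$. Let $H_u=H-v-u$, and
define $f_u$ on $\cM_{H_u}$ by $f_u(N)=f(N\cup\{uv\})$. For $M\in\cM_{H-v}$, let
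$M^u\in\cM_H$ be obtained by removing the edge at $u$, if there is one, and adding
$uv$. Put
\begin{gather*}
 r=\frac{Z_{H-v}}{Z_H},\qquad s_u=\frac{Z_{H_u}}{Z_{H-v}},\qquad
 p_u=\Pr_{M\sim\mu_H}[uv\in M]=\lambda rs_u,\\
 c=\E_{H-v}f,\qquad a_u=\E_{H_u}f_u,\qquad b_u=\E_{M\sim\mu_{H-v}}f(M^u).
\end{gather*}
Both $r$ and $s_u$ are probabilities that a vertex is free, so they lie in
$[\frac1{1+\kappa},1]$. Let $z$ be given by Lemma~\ref{lem:star} for $r$, $c$ and
the numbers $b_u$.

\paragraph{Step 1: splitting the entropy.}
We have $\Psi(\E_Hf,c)\le B(\E_Hf,z)+\kappa B(c,z)$. Apply~\eqref{eq:bias} under
$\mu_H$, condition on the partner of $v$, and apply~\eqref{eq:bias} under each
conditional law. This gives
\begin{align}
 \Ent^\Phi_H[f]+\Psi(\E_Hf,c)
 &\le\E_HB(f,z)+\kappa B(c,z)\notag\\
 &=r\Ent^\Phi_{H-v}[f]+(\kappa+r)B(c,z)
   +\sum_up_u\bigl(\Ent^\Phi_{H_u}[f_u]+B(a_u,z)\bigr).\label{eq:step1}
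\end{align}

\paragraph{Step 2: splitting the energy.}
The adjacent pairs in which $v$ is free in both matchings contribute
$r\,\cD_{H-v}(f)$ to $\cD_H(f)$. Those in which both matchings contain $uv$
contribute $p_u\cD_{H_u}(f_u)$.

The pairs $\{M,M^u\}$ with $M\in\cM_{H-v}$ are also adjacent. They belong to
neither class, and different choices of $(M,u)$ give different pairs. Since
$|M^u|-|M|\in\{0,1\}$ and $\lbar\min\{1,\lambda\}=\lambda$, their weights satisfy
\[
 \lbar\min\{\mu_H(M),\mu_H(M^u)\}\ge\lambda\,\mu_H(M)=\lambda r\,\mu_{H-v}(M).
\]
Jensen's inequality gives
$\E_{M\sim\mu_{H-v}}\Theta(f(M^u),f(M))\ge\Theta(b_u,c)$. Therefore
\begin{equation}\label{eq:step2}
 \lbar\,\cD_H(f)\ge r\lbar\,\cD_{H-v}(f)+\sum_up_u\lbar\,\cD_{H_u}(f_u)
 +\lambda r\sum_u\Theta(b_u,c).
\end{equation}

\paragraph{Step 3: using the slack.}
We claim that, for every $u$,
\begin{equation}\label{eq:step3}
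 B(a_u,z)\le S_{H_u}(f_u)+B(b_u,z)/s_u .
\end{equation}
If $u$ is isolated in $H-v$, then $s_u=1$ and $b_u=a_u$. The claim then reads
$S_{H_u}(f_u)\ge0$, which holds by induction.

Otherwise, draw $M\sim\mu_{H-v}$ and condition on the partner of $u$. With
probability $s_u$ the vertex $u$ is free, and then $M^u\setminus\{uv\}$ has law
$\mu_{H_u}$. If $u$ is matched to $w$, then
$M^u\setminus\{uv\}=M\setminus\{uw\}$ has law $\mu_{H_u-w}$. Hence
\[
 b_u=s_ua_u+(1-s_u)y_u,
\]
where $y_u$ is a convex combination of the numbers $\E_{H_u-w}f_u$, with $w$
ranging over the neighbors of $u$ in $H-v$. The induction
hypothesis~\eqref{eq:deletion} for $H_u$ gives
$\Psi(a_u,\E_{H_u-w}f_u)\le S_{H_u}(f_u)$ for each such $w$. By convexity,
$\Psi(a_u,y_u)\le S_{H_u}(f_u)$. Now~\eqref{eq:step3} follows from
Lemma~\ref{lem:mixture}.

\paragraph{Step 4: conclusion.}
Subtract~\eqref{eq:step1} from~\eqref{eq:step2}. Then use~\eqref{eq:step3}, the
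identity $p_u/s_u=\lambda r$, and the induction hypothesis $S_{H-v}(f)\ge0$:
\begin{align*}
 S_H(f)-\Psi(\E_Hf,c)
 &\ge rS_{H-v}(f)+\sum_up_u\bigl(S_{H_u}(f_u)-B(a_u,z)\bigr)\\
 &\qquad-(\kappa+r)B(c,z)+\lambda r\sum_u\Theta(b_u,c)\\
 &\ge\lambda r\sum_u\Theta(b_u,c)-(\kappa+r)B(c,z)-\lambda r\sum_uB(b_u,z).
\end{align*}
The last expression is nonnegative by the choice of $z$.
\end{proof}

\subsection{Mixing time via entropy decay}\label{sec:mixing}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
Suppose first that $\lambda\ge1/(20m)$. Let $Q_t=\mathrm e^{t(\PJS-I)}$, fix a
starting state $x$, and let $h_t=Q_t(x,\cdot)/\mu$. For $t>0$ we have $h_t>0$ and
$\frac{\mathrm d}{\mathrm dt}\Ent_\mu[h_t]=-\cE(h_t,\log h_t)$. So
Theorem~\ref{thm:main} gives
\[
 \Ent_\mu[h_t]\le\mathrm e^{-t/(\lbar m)}\log\frac1{\mu(x)} .
\]
Since $Z_G\le(1+\lambda)^m$ and $\lambda^{-|x|}\le(1+1/\lambda)^m$, we have
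$\log(1/\mu(x))\le m\log(2+\lambda+20m)$. By Pinsker's inequality,
$Q_t(x,\cdot)$ is within total variation distance $1/10$ of $\mu$ whenever
\[
 t\ge t_1:=\lbar m\log\bigl(50m\log(2+\lambda+20m)\bigr)
 =O\bigl(\lbar m(\log n+\log\log(\mathrm e\lbar))\bigr).
\]

We pass to the lazy chain as in~\cite[Theorem~20.3]{LP17}. For an integer $t$, the
kernel $\Pzz^{4t}$ makes $\mathrm{Bin}(4t,\frac12)$ steps of $\PJS$, while
$Q_t\PJS^t$ makes $t+\mathrm{Poisson}(t)$ steps. Both counts have mean $2t$ and
variance $t$. By the local central limit theorem, their laws are within total
variation distance $1/20$ once $t$ exceeds an absolute constant $t_0$. Applying
$\PJS^t$ does not increase the distance to $\mu$. So for integers
$t\ge\max\{t_0,t_1\}$, the law $\Pzz^{4t}(x,\cdot)$ is within
$3/20<1/(2\mathrm e)$ of $\mu$.

Now suppose that $\lambda<1/(20m)$, and let $(X_t)$ be the lazy chain. One step
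decreases $|X_t|$ by one with probability $|X_t|/(2m)$, and increases it by one
with probability at most $\lambda/2$. Hence
\[
 \E|X_{t+1}|\le\Bigl(1-\frac1{2m}\Bigr)\E|X_t|+\frac\lambda2,
 \qquad\text{and so}\qquad
 \E|X_t|\le n\,\mathrm e^{-t/(2m)}+\lambda m .
\]
For $t\ge2m\log(20n)$, the matching $X_t$ is therefore empty with probability at
least $9/10$. Letting $t\to\infty$ shows the same for a sample from $\mu$. Thus
the two laws are within $1/10$ of each other.
\end{proof}

\section{Related Work and Future Directions}

Proving functional inequalities by conditioning and induction goes back to the
martingale method of Lu and Yau~\cite{LY93} and the decomposition theorems of
Jerrum, Son, Tetali and Vigoda~\cite{JSTV04}. The vertex recursion is that of
Heilmann and Lieb~\cite{HL72}, and following it for two levels is familiar from
the correlation decay analysis of Bayati et al.~\cite{BGKNT07}. The move
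$M\mapsto M^u$ is one step in the unwinding of an alternating path
in~\cite{JS89}. For $\Phi$-entropies see Chafa\"i~\cite{Cha04}, and for the
modified log-Sobolev inequality see Bobkov and Tetali~\cite{BT06}.

The closest argument is that of~\cite{CFJMYZ25}. It also splits the Dirichlet form
over conditional distributions, and we follow it in combining~\eqref{eq:ds} with
the convexity of $(\sqrt x-\sqrt y)^2$. There, the conditional distributions are
compared by flows along whole alternating paths and cycles, whose lengths and
congestion must be estimated. The extra term in~\eqref{eq:deletion} replaces those
estimates. To our knowledge, this inequality and the resulting degree-free
$O_\lambda(m\log n)$ bound are new.

The bound on $\gamma$ is sharp up to a factor $4$, for every $\lambda$. If $G$ has
a $4$-cycle as a component, then the indicator that $M$ contains a given perfect
matching of that cycle shows that $\gamma\le4/(\lbar m)$.

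Our proof relies on exchange moves, so it does not recover the results
of~\cite{CCZ26,MY26} for single-edge Glauber dynamics. It would be interesting to
find a similar induction for that chain, and to extend to all graphs the
$O(m\log n)$ bound that Chen, Liu and Vigoda~\cite{CLV21} proved for it when the
degree is bounded.

\end{document}
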